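\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\COP}{\mathcal{COP}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\qrk}{qrk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sat}{sat}

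\title[Semidefinite bounds with free multipliers]{Semidefinite bounds for the stability number need exponential size, even with free multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A copositivity certificate may multiply the quadratic form by a function chosen together with the certificate. The resulting approximations of the copositive cone need not be convex, and they escape known obstructions to semidefinite representation. Membership nevertheless remains a semidefinite feasibility problem.

We determine the worst-case cost of such approximations for the stability number. Whatever multipliers and basis are used, size $2^{\Omega(n)}$ is necessary to approximate the stability number of $n$-vertex graphs within any constant factor. Size $2^{O(n)}$ is known to suffice for computing it exactly. In particular, the hierarchy of Vargas, Vera and Dickinson needs $\Theta(n)$ levels in the worst case, which answers their question on graphs of unbounded rank. The proof extends the lower bound method of Lee, Raghavendra and Steurer from positive semidefinite factorizations to quotients of such factorizations, which can be exponentially smaller.
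\end{abstract}

\maketitle

\section{Introduction}

The \emph{stability number} $\alpha(G)$ of a graph $G$ is the largest number of pairwise nonadjacent vertices. It is NP-hard to compute, and many of the strongest known upper bounds on it come from semidefinite programming (SDP). Usually one fixes a convex relaxation, and the graph enters only through the objective or the right-hand side. For relaxations of this kind there are unconditional size lower bounds, beginning with the work of Lee, Raghavendra and Steurer~\cite{LRS}.

Vargas, Vera and Dickinson~\cite{VVD} proposed bounds of a different kind. Their certificate contains a free multiplier, so the graph enters the coefficients of the semidefinite constraint. The first level of their hierarchy is exact on graphs that need many levels of earlier hierarchies. They found no graph that needs more than two levels, and they asked for a family of graphs that needs unboundedly many.

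Behind this lies a broader question. Can some choice of multipliers, polynomial or not, give a small SDP that bounds $\alpha(G)$ well for all graphs? We show that it cannot, without any assumption from complexity theory.

\subsection{Copositive bounds for the stability number}

Let $\CS^n$ be the space of real symmetric $n\times n$ matrices and $\CS^n_+$ its positive semidefinite (psd) cone. The copositive cone is
\[
\COP_n=\{M\in\CS^n: x^TMx\ge0\text{ for all }x\in\R^n_+\}.
\]
Write $A_G$, $I$ and $J$ for the adjacency, identity and all-ones matrices. De Klerk and Pasechnik~\cite{dKP} showed that
\[
\alpha(G)=\min\{t: t(A_G+I)-J\in\COP_n\}.
\]
Replacing $\COP_n$ by any subset therefore gives an upper bound on $\alpha(G)$.

Let $\CH_{n,r}$ be the closed cone generated by the monomials of degree $r+2$ and by the forms $x^\beta\ell(x)^2$ with $|\beta|=r$ and $\ell$ linear. Pe\~na, Vera and Zuluaga~\cite{PVZ}, following Parrilo~\cite{Parrilo}, considered the cones
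\[
\CQ_n^{(r)}=\{M\in\CS^n:(x_1+\dots+x_n)^r\,x^TMx\in\CH_{n,r}\}.
\]
The cone $\widetilde\CQ_n^{(r)}$ of~\cite{VVD} consists of the matrices $M$ with $p(x)\,x^TMx\in\CH_{n,r}$ for \emph{some} form $p$ of degree $r$ whose coefficients are nonnegative and sum to one. Both families increase with $r$. The bound obtained from $\widetilde\CQ_n^{(r)}$ is denoted by $\tilde\nu^{(r)}(G)$. The \emph{$\tilde\nu$-rank} of $G$ is the least $r$ for which this bound equals $\alpha(G)$.

Baek and Vargas~\cite{BV} recently proved the de Klerk--Pasechnik conjecture in the strong form
\begin{equation}\label{eq:BV}
\alpha(G)(A_G+I)-J\in\CQ_n^{(\alpha(G)-1)}.
\end{equation}
Thus the $\tilde\nu$-rank is always at most $\alpha(G)-1$.

\subsection{Multiplier schemes}

We keep only two features of $\widetilde\CQ_n^{(r)}$: the multipliers form a convex set, and each of them certifies all psd matrices.

\begin{definition}\label{def:scheme}
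A \emph{multiplier scheme} of size $s$ on $\CS^n$ is a pair $(\CK,\CP)$ with the following properties.
\begin{enumerate}
\item[(i)] $\CK$ is a closed cone of the form $\pi(\CS^s_+\cap\CL)$, where $\CL\subseteq\CS^s$ is a subspace and $\pi$ is a linear map.
\item[(ii)] $\CP$ is a convex set of linear maps from $\CS^n$ to the ambient space of $\CK$.
\item[(iii)] $\Phi(\CS^n_+)\subseteq\CK$ for every $\Phi\in\CP$.
\end{enumerate}
The scheme \emph{accepts} $M$ if $\Phi(M)\in\CK$ for some $\Phi\in\CP$. It is \emph{sound} if it accepts only copositive matrices.
\end{definition}

No bound is placed on the complexity of $\CP$. When $\CP$ has a semidefinite description, deciding whether a given matrix is accepted is an SDP feasibility problem.

\begin{example}\label{ex:schemes}
The following schemes are sound.
\begin{enumerate}
\item[(a)] Take $\CK=\CH_{n,r}$ and the maps $M\mapsto p(x)\,x^TMx$, with $p$ as above. The accepted set is $\widetilde\CQ_n^{(r)}$, and the size is at most $(n+1)\binom{n+r+2}{r+2}$. Keeping only the multiplier proportional to $(\sum_i x_i)^r$ gives $\CQ_n^{(r)}$.
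\item[(b)] Let $\CU$ be any finite-dimensional space of polynomials, and let $\Sigma(\CU)$ be the closed cone of sums of squares of its elements. Put $P_M(x)=\sum_{i,j}M_{ij}x_i^2x_j^2$. Take $\CK=\Sigma(\CU+\sum_ix_i^2\,\CU)$ and the maps $M\mapsto qP_M$ with $0\ne q\in\Sigma(\CU)$. The size is at most $(n+1)\dim\CU$. This scheme accepts $M$ whenever $P_M$ is a quotient of two elements of $\Sigma(\CU)$, as in Hilbert's seventeenth problem.
\item[(c)] Take any cone $\CK$ as in (i) with $\CS^n_+\subseteq\CK\subseteq\COP_n$, and let $\CP$ consist of the identity map. These are the usual convex approximations.
\end{enumerate}
\end{example}

\subsection{Earlier lower bounds}

Lee, Raghavendra and Steurer~\cite{LRS} proved that semidefinite lifts of the correlation polytope have size $2^{\Omega(n^{2/13})}$. They also proved that SDP relaxations improving on the ratio $7/8$ for Max-3-Sat have superpolynomial size. For linear relaxations of constraint satisfaction problems, weakly exponential bounds are due to Kothari, Meka and Raghavendra~\cite{KMR}.

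These results concern convex relaxations, and bounds for convex relaxations do not transfer to multiplier schemes. For instance, $\COP_5$ has no semidefinite lift of any size~\cite{BKT}, whereas $\COP_5=\widetilde\CQ_5^{(1)}$~\cite{VVD}. Section~\ref{sec:sep} gives an exponential separation for finite matrices.

For certificates with denominators, the closest result known to us is that of Blekherman, Gouveia and Pfeiffer~\cite{BGP}. They construct nonnegative quartics that require multipliers of degree linear in $n$. A degree bound, however, does not exclude a small space $\CU$ of polynomials of high degree.

\subsection{Contribution}

Our main result applies even to exponentially many schemes used in parallel.

\begin{theorem}\label{thm:main}
For every integer $C\ge1$ there is $c>0$ such that the following holds for all large $n$. Consider any collection of at most $2^{cn}$ sound multiplier schemes on $\CS^n$, each of size at most $2^{cn}$. Then there is an $n$-vertex graph $G$ such that none of the schemes accepts $t(A_G+I)-J$ for any $t\le C\alpha(G)$.
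\end{theorem}

By~\eqref{eq:BV}, the single cone $\CQ_n^{(n-1)}$ is exact on all $n$-vertex graphs, and it has size $2^{O(n)}$. So the optimal size is $2^{\Theta(n)}$, both for exact computation and for approximation within any constant factor.

\begin{corollary}\label{cor:main}
For every integer $C\ge2$ there is $c'>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(i)] Some $n$-vertex graph $G$ satisfies $\tilde\nu^{(r)}(G)\ge C\alpha(G)$ for all $r\le c'n$. In particular, the largest $\tilde\nu$-rank of an $n$-vertex graph is $\Theta(n)$, and $\widetilde\CQ_n^{(r)}=\COP_n$ requires $r>c'n$.
\item[(ii)] Let $\CU$ be a space of polynomials. Suppose that for every $n$-vertex graph $G$, the quartic $P_M$ with $M=C\alpha(G)(A_G+I)-J$ is a quotient of two elements of $\Sigma(\CU)$. Then $\dim\CU\ge2^{c'n}$.
\end{enumerate}
\end{corollary}

The proof has three steps. First, a sound scheme expresses the values $y^TMy$ as quotients of two psd factorizations, up to arbitrarily small error. Second, a quotient allows us to rescale every evaluation point freely, and we use this freedom to control all denominators at once. Third, on a suitable restriction the numerator and the denominator are both exponentially close to sums of squares of low degree. This is impossible for a random system of parity equations.

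Several ideas come from earlier work. The use of pattern matrices~\cite{Sherstov}, matrix square roots and pseudo-expectations follows~\cite{LRS}. The rescaling is Forster's~\cite{Forster}, which Razborov and Sherstov~\cite{RS} combined with pattern matrices to bound sign-rank. The graphs are variants of those of Feige et al.~\cite{FGLSS}, used for SDP hierarchies in~\cite{Schoenebeck,Tulsiani}. Treating one block of variables at a time is familiar from lifting theorems. We also recall a similar use of matrix square roots in recent work on semidefinite lifts of the matching polytope, for which we have no precise reference. We therefore claim no priority for Section~\ref{sec:blocks} or for the special case of convex relaxations. The contribution is the lower bound in the presence of multipliers.

\section{Preliminaries}

We write $\ip PB=\tr(PB)$ for symmetric matrices and $\|\cdot\|_F$ for the Frobenius norm. Recall that $\|Z\|_F\le\tr Z$ for $Z\succeq0$. Expectations over finite sets are uniform.

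For $R\subseteq[m]$ let $\chi_R(z)=\prod_{i\in R}z_i$. Every function on $\{\pm1\}^m$ is a unique linear combination of these characters, and its degree is the largest $|R|$ that occurs. We denote by $\Sigma_d$ the cone of sums of squares of functions of degree at most $d$.

\subsection{Quotient rank and pattern matrices}

The \emph{psd rank} of a matrix $F$ is the least $s$ such that $F_{ij}=\ip{P_i}{B_j}$ for some $P_i,B_j\in\CS^s_+$; see~\cite{GPT}. We need the following variant.

\begin{definition}
The \emph{quotient rank} $\qrk(F)$ of a finite matrix $F$ is the least $s$ with the following property. For every $\varepsilon>0$ there are $P_i,Q_i,B_j\in\CS^s_+$ such that
\[
\ip{Q_i}{B_j}>0\quad\text{and}\quad\left|F_{ij}-\frac{\ip{P_i}{B_j}}{\ip{Q_i}{B_j}}\right|\le\varepsilon\qquad\text{for all }i,j.
\]
If there is no such $s$, we put $\qrk(F)=\infty$.
\end{definition}

The quotient rank exceeds the psd rank by at most one. It does not increase when a row is multiplied by a positive constant, or when a nonnegative constant is added to a row. To see the latter two facts, replace $P_i$ by $aP_i+a'Q_i$.

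Fix integers $b,m\ge1$ and put $\Omega=\{\pm1\}^b$. For $w=(w^1,\dots,w^m)\in\Omega^m$ and $S\in[b]^m$, let
\[
w_S=(w^1_{S_1},\dots,w^m_{S_m})\in\{\pm1\}^m .
\]
Thus $S$ selects one bit from each block of $w$. The \emph{pattern matrix} of $f:\{\pm1\}^m\to\R$ is
\[
F_{f,b}(S,w)=f(w_S).
\]
A set $\CR\subseteq[b]^m$ is \emph{large} if $|\CR|\ge2^{-m}b^m$. We write $F_{f,b}[\CR]$ for the submatrix with rows in $\CR$.

\subsection{Random parity equations}

A \emph{random parity equation} has the form $\chi_e(z)=\sigma_e$, where $e$ is a uniform $3$-element subset of $[m]$ and $\sigma_e$ is an independent uniform sign.

\begin{theorem}[Grigoriev~\cite{Grigoriev}, Schoenebeck~\cite{Schoenebeck}]\label{thm:GS}
For every integer $\beta\ge1$ there is $c_\beta>0$ such that the following holds with probability $1-o(1)$ for a system of $\beta m$ independent random parity equations. There is a linear functional $L_0$ on the functions on $\{\pm1\}^m$ with $L_0(1)=1$ and $|L_0(\chi_R)|\le1$ for all $R$, such that
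\[
L_0(g^2)\ge0\quad\text{and}\quad L_0(\chi_eg^2)=\sigma_eL_0(g^2)
\]
for every equation of the system and every $g$ of degree at most $c_\beta m$.
\end{theorem}

The functional constructed there takes values in $\{0,\pm1\}$ on characters of low degree, and we set it to zero on the others. The bound $|L_0(\chi_R)|\le1$, the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{eq:normL}
|L_0(h)|\le2^{m/2}\|h\|_\infty\qquad\text{for all }h.
\end{equation}

\section{Structural properties of schemes and quotients}

This section contains the three tools used in the lower bound. None of them involves graphs.

\subsection{From schemes to quotients}

Definition~\ref{def:scheme} does not mention evaluation at points. The next lemma recovers it from soundness and convexity.

\begin{lemma}\label{lem:eval}
Let $(\CK,\CP)$ be a sound scheme of size $s$. Let $(M_i)$ be a finite family of accepted matrices and $(y_j)$ a finite family of unit vectors in $\R^n_+$. Then the matrix with entries $y_j^TM_iy_j$ has quotient rank at most $s$.
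\end{lemma}

\begin{proof}
Choose $\Phi_i\in\CP$ with $\Phi_i(M_i)\in\CK$, and fix $\eta\in(0,1)$. The matrix $D_j=(1-\eta)I-y_jy_j^T$ is not copositive. Since $\CP$ is convex and the scheme is sound, the polytope $\operatorname{conv}\{\Phi_i(D_j)\}_i$ is disjoint from the closed cone $\CK$. Hence there is a linear functional $\lambda_j$ that is nonnegative on $\CK$ and satisfies $\lambda_j(\Phi_i(D_j))<0$ for all $i$.

Define $W_{ij}\in\CS^n$ by $\ip{W_{ij}}M=\lambda_j(\Phi_i(M))$. Property (iii) gives $W_{ij}\succeq0$, and the choice of $\lambda_j$ gives $y_j^TW_{ij}y_j>(1-\eta)\tr W_{ij}$. In particular $\tr W_{ij}>0$. The matrix $W=W_{ij}/\tr W_{ij}$ satisfies
\[
\|W-y_jy_j^T\|_F^2=\|W\|_F^2-2y_j^TWy_j+1\le2\eta.
\]
Therefore
\begin{equation}\label{eq:ratio}
\left|\,y_j^TM_iy_j-\frac{\lambda_j(\Phi_i(M_i))}{\lambda_j(\Phi_i(I))}\right|\le\sqrt{2\eta}\,\|M_i\|_F .
\end{equation}

Now write $\CK=\pi(\CS^s_+\cap\CL)$. After restricting to the range of an element of $\CS^s_+\cap\CL$ of maximum rank, which does not increase $s$, we may assume that $\CL$ contains a positive definite matrix. The dual cone of $\CS^s_+\cap\CL$ is then $\CS^s_++\CL^\perp$. So there is $B_j\succeq0$ with $\lambda_j(\pi(Z))=\ip Z{B_j}$ for all $Z\in\CL$.

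Choose $P_i,Q_i\in\CS^s_+\cap\CL$ with $\pi(P_i)=\Phi_i(M_i)$ and $\pi(Q_i)=\Phi_i(I)$. The fraction in~\eqref{eq:ratio} equals $\ip{P_i}{B_j}/\ip{Q_i}{B_j}$, and its denominator is $\tr W_{ij}>0$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Rescaling}

The denominators $\ip{Q_i}{B_j}$ may have very different magnitudes. On the other hand, a quotient does not change when $B_j$ is multiplied by a positive number. We exploit this through a version of Forster's theorem~\cite{Forster}; see also~\cite{Barthe,DKT}. We include a proof because we need it for psd matrices with no assumption of general position.

\begin{lemma}\label{lem:forster}
Let $X$ be a finite set and let $B(w)\in\CS^s_+\setminus\{0\}$ for $w\in X$. There are a nonempty set $X'\subseteq X$, an $s\times r$ matrix $U$ with $r\le s$, and matrices $\widehat B(w)\in\CS^r_+$ such that:
\begin{enumerate}
\item[(i)] for $w\in X'$, we have $\tr\widehat B(w)=1$, and $B(w)$ is a positive multiple of $U\widehat B(w)U^T$;
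\item[(ii)] for $w\notin X'$, we have $\widehat B(w)=0$;
\item[(iii)] $\E_{w\in X}\widehat B(w)\succeq I/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $V$, let $\mu(V)$ be the fraction of $w\in X$ for which the range of $B(w)$ lies in $V$. Among the nonzero subspaces maximizing $\mu(V)/\dim V$, choose one, $V_0$, of least dimension $r$. Then $\mu(V_0)/r\ge1/s$. Let $X'$ be the set counted by $\mu(V_0)$, and identify $V_0$ with $\R^r$. For every proper nonzero subspace $V\subset\R^r$, the fraction of $w\in X'$ with range in $V$ is less than $\dim V/r$.

We claim that $\Psi(H)=\E_{w\in X'}\log\ip H{B(w)}$ attains its minimum over the matrices $H\succ0$ with $\det H=1$. Take a minimizing sequence $H_k$, with eigenvalues $e^{h_{k,1}}\ge\dots\ge e^{h_{k,r}}$. Passing to a subsequence, assume that corresponding orthonormal eigenvectors converge to $v_1,\dots,v_r$. Let $j(w)$ be the least $j$ with $v_j^TB(w)v_j>0$. Then
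\[
\log\ip{H_k}{B(w)}\ge h_{k,j(w)}-O(1)\qquad(k\to\infty).
\]
Let $p_j$ be the fraction of $w\in X'$ with $j(w)\le j$. If $j(w)>j$, then the range of $B(w)$ lies in the span of $v_{j+1},\dots,v_r$. Hence $p_j>j/r$ for $1\le j<r$. Since $\sum_jh_{k,j}=0$, summation by parts gives
\[
\Psi(H_k)\ge\sum_{j=1}^{r-1}\Big(p_j-\frac jr\Big)(h_{k,j}-h_{k,j+1})-O(1).
\]
So the numbers $h_{k,j}$ are bounded, and the claim follows by compactness.

At a minimizer $H$, the matrix $\E_{w\in X'}B(w)/\ip H{B(w)}$ is a multiple of $H^{-1}$. Pairing with $H$ shows that it equals $H^{-1}/r$. For $w\in X'$ put
\[
\widehat B(w)=\frac{H^{1/2}B(w)H^{1/2}}{\ip H{B(w)}},
\]
and put $\widehat B(w)=0$ otherwise. Let $U$ be $H^{-1/2}$ followed by the inclusion of $V_0$ in $\R^s$. Then (i) and (ii) hold, and $\E_{w\in X}\widehat B(w)=\mu(V_0)I/r\succeq I/s$.
\end{proof}

\subsection{Averaging over blocks}\label{sec:blocks}

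For $B:\Omega^m\to\CS^s_+$ and $S\in[b]^m$, define
\[
B_S(z)=\E\,[\,B(w)\mid w_S=z\,],\qquad z\in\{\pm1\}^m .
\]
We show that for a typical $S$ this function is a matrix sum of squares whose coefficients decay geometrically with the degree. Put
\[
\phi(z)=\bigotimes_{i=1}^m\begin{pmatrix}1\\ b^{-1/4}z_i\end{pmatrix}=\big(b^{-|R|/4}\chi_R(z)\big)_{R\subseteq[m]} .
\]

\begin{proposition}\label{prop:blocks}
For every $B:\Omega^m\to\CS^s_+$ there are matrices $\Gamma_S\in\CS^{2^ms}_+$, $S\in[b]^m$, such that
\[
B_S(z)=(\phi(z)\otimes I_s)^T\,\Gamma_S\,(\phi(z)\otimes I_s)\quad\text{for all }z,
\qquad
\E_S\|\Gamma_S\|_F^2\le2^m\,\E_w\|B(w)\|_F^2 .
\]
\end{proposition}

\begin{proof}
We begin with $m=1$. Fix $i\in[b]$ and put
\[
X=\tfrac12\big(B_i(1)^{1/2}+B_i(-1)^{1/2}\big),\qquad Y=\tfrac12\big(B_i(1)^{1/2}-B_i(-1)^{1/2}\big).
\]
Write $\bar B=\E_wB(w)$ and $D_i=\E_w\,w_iB(w)$. Then
\[
X\pm Y\succeq0,\qquad X^2+Y^2=\bar B,\qquad XY+YX=D_i .
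\]
Let $W=\left(\begin{smallmatrix}X\\ b^{1/4}Y\end{smallmatrix}\right)$ and $\Gamma_i=WW^T$. Since $(\phi(z)\otimes I_s)^TW=X+zY=B_i(z)^{1/2}$, the required identity holds.

To bound the norm we use the argument behind the Powers--St\o rmer inequality~\cite{PS}. If $v$ is a unit eigenvector of $Y$ with eigenvalue $\tau$, then $v^TXv\ge|\tau|$, and so
\[
|v^TD_iv|=2|\tau|\,v^TXv\ge2\tau^2 .
\]
Summing the squares over an orthonormal eigenbasis gives $\|Y^2\|_F\le\frac12\|D_i\|_F$. Also $0\preceq X^2\preceq\bar B$. Hence
\[
\|\Gamma_i\|_F=\|W^TW\|_F=\|X^2+\sqrt b\,Y^2\|_F\le\|\bar B\|_F+\tfrac12\sqrt b\,\|D_i\|_F .
\]
By Bessel's inequality for the orthonormal functions $1,w_1,\dots,w_b$,
\[
\E_i\|\Gamma_i\|_F^2\le2\|\bar B\|_F^2+\tfrac12\sum_{i=1}^b\|D_i\|_F^2\le2\,\E_w\|B(w)\|_F^2 .
\]

Now let $m>1$, and write $w=(w',w^m)$, $S=(S',i)$ and $z=(z',z_m)$. Apply the case $m=1$ to $B(w',\cdot)$ for each $w'$. This gives functions $B^{(i)}:\Omega^{m-1}\to\CS^{2s}_+$ such that
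\[
\E\,[\,B(w',w^m)\mid w^m_i=z_m\,]=(\phi(z_m)\otimes I_s)^TB^{(i)}(w')\,(\phi(z_m)\otimes I_s)
\]
and $\E_i\E_{w'}\|B^{(i)}(w')\|_F^2\le2\,\E_w\|B(w)\|_F^2$. Average the identity over all $w'$ with $w'_{S'}=z'$, and apply the induction hypothesis to each $B^{(i)}$. The result follows because $(\phi(z')\otimes I_{2s})(\phi(z_m)\otimes I_s)=\phi(z)\otimes I_s$.
\end{proof}

\begin{corollary}\label{cor:blocks}
Let $B:\Omega^m\to\CS^s_+$ satisfy $\tr B(w)\le1$ for all $w$. Let $\CR$ be large, let $d\ge0$ be an integer, and put
\begin{equation}\label{eq:eps}
\varepsilon=8^m\,b^{-(d+1)/4}.
\end{equation}
There is $S\in\CR$ with the following property. For every $Z\in\CS^s_+$ there is $h\in\Sigma_d$ such that
\[
|\ip Z{B_S(z)}-h(z)|\le\varepsilon\tr Z\qquad\text{for all }z.
\]
\end{corollary}

\begin{proof}
Since $\CR$ is large, Proposition~\ref{prop:blocks} gives $S\in\CR$ with $\|\Gamma_S\|_F^2\le4^m$. Let $\Gamma_{R,R'}$ denote the $s\times s$ blocks of $\Gamma_S$. Then
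\[
\ip Z{B_S(z)}=\sum_{R,R'}\gamma_{R,R'}\chi_R(z)\chi_{R'}(z),\qquad\gamma_{R,R'}=b^{-(|R|+|R'|)/4}\tr(Z\Gamma_{R,R'}).
\]
The matrix $(\gamma_{R,R'})$ is psd, because $\ip{aa^T\otimes Z}{\Gamma_S}\ge0$ for every vector $a$. Keeping only the terms with $|R|,|R'|\le d$ therefore gives a function $h\in\Sigma_d$. At most $4^m$ terms are omitted, and each has absolute value at most $b^{-(d+1)/4}\,2^m\tr Z$.
\end{proof}

\section{The quotient rank of pattern matrices}

We first reduce lower bounds on the quotient rank to the construction of one linear functional. This functional must be strictly negative on the product of $f$ with every nonzero square of low degree.

\begin{theorem}\label{thm:lifting}
Let $f:\{\pm1\}^m\to[-1,1]$ and $\kappa>0$. Suppose that a linear functional $L$ satisfies $|L(h)|\le\|h\|_\infty$ for all $h$, and
\begin{equation}\label{eq:strict}
L(g^2)\ge0,\qquad L(fg^2)\le-\kappa\,\E g^2\qquad\text{whenever }\deg g\le d .
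\end{equation}
Then, for every $b$ and every large $\CR\subseteq[b]^m$,
\[
\qrk\big(F_{f,b}[\CR]\big)^2\ge\frac{\kappa\,b^{(d+1)/4}}{5\cdot8^m}.
\]
\end{theorem}

\begin{proof}
Let $s$ be the quotient rank, which we may assume finite, and let $\varepsilon$ be as in~\eqref{eq:eps}. We must show that $\kappa\le5s^2\varepsilon$. Taking $g=1$ in~\eqref{eq:strict} gives $\kappa\le1$, so we may assume $\varepsilon\le1$.

Choose $P_S,Q_S,B(w)\in\CS^s_+$ that represent $F_{f,b}[\CR]$ with error at most $\varepsilon$. Every $B(w)$ is nonzero, so Lemma~\ref{lem:forster} applies with $X=\Omega^m$. Apply Corollary~\ref{cor:blocks} to the resulting function $\widehat B$, and fix the row $S\in\CR$ that it provides.

Put $P=U^TP_SU$ and $Q=U^TQ_SU$. For $w\in X'$ we have $\ip Q{\widehat B(w)}>0$, so $Q\neq0$. Divide both matrices by $\tr Q$, so that $\tr Q=1$. For every $w\in\Omega^m$,
\begin{equation}\label{eq:pointwise}
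\big|\ip P{\widehat B(w)}-f(w_S)\ip Q{\widehat B(w)}\big|\le\varepsilon\,\ip Q{\widehat B(w)}\le\varepsilon .
\end{equation}
Indeed, on $X'$ this is the original approximation, and outside $X'$ both inner products vanish. In particular $\ip P{\widehat B(w)}\le2$. Averaging over $w$ and using Lemma~\ref{lem:forster}(iii), we obtain
\[
\tr P\le2s,\qquad\E_w\ip Q{\widehat B(w)}\ge1/s .
\]

Let $p(z)=\ip P{\widehat B_S(z)}$ and $q(z)=\ip Q{\widehat B_S(z)}$. Then $\E q\ge1/s$. Averaging~\eqref{eq:pointwise} over $w_S=z$ gives $\|p-fq\|_\infty\le\varepsilon$. By the choice of $S$ there are $p_0,q_0\in\Sigma_d$ with
\[
\|p-p_0\|_\infty\le2s\varepsilon,\qquad\|q-q_0\|_\infty\le\varepsilon .
\]
Thus $\|p_0-fq_0\|_\infty\le4s\varepsilon$ and $\E q_0\ge1/s-\varepsilon$. Now~\eqref{eq:strict} yields
\[
\kappa\Big(\frac1s-\varepsilon\Big)\le-L(fq_0)\le L(p_0-fq_0)\le4s\varepsilon .
\]
Since $\kappa\le1$, this gives $\kappa\le5s^2\varepsilon$.
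\end{proof}

\subsection{A hard function}

The functional $L_0$ of Theorem~\ref{thm:GS} does not satisfy~\eqref{eq:strict}, because it vanishes on some nonzero squares. We repair this by flipping a small number of variables.

A \emph{$k$-system} is a list of $N$ constraints, each a conjunction of $k$ parity equations. Let $V_j\subseteq[m]$ be the set of variables in constraint $j$, so that $|V_j|\le3k$. Let $\sat_j$ be the indicator function of that constraint, and put $\val=\frac1N\sum_j\sat_j$.

\begin{lemma}\label{lem:system}
For every $k\ge1$ and $\theta\in(0,1)$ there is $\delta>0$ such that the following holds for all large $m$, with $d=\lfloor\delta m\rfloor$. There is a $k$-system with $N=\lceil16/\theta^2\rceil m$ constraints such that:
\begin{enumerate}
\item[(i)] $\val(z)\le2^{-k}+\theta/4$ for all $z$;
\item[(ii)] every set of at most $d$ variables meets at most $\theta N/2$ of the sets $V_j$;
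\item[(iii)] there is a functional $L_0$ with $L_0(1)=1$ that satisfies~\eqref{eq:normL}, is nonnegative on $\Sigma_{d+3k}$, and has $L_0(\sat_j\,g^2)=L_0(g^2)$ for all $j$ and all $g$ of degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all $kN$ equations independently at random. Let $\beta=k\lceil16/\theta^2\rceil$ and $\delta=\min\{c_\beta/2,\ \theta/(12k)\}$.

A fixed $z$ satisfies each constraint independently with probability $2^{-k}$. A fixed set of at most $d$ variables meets each $V_j$ independently with probability at most $3k\delta\le\theta/4$. By Hoeffding's inequality, each of these two frequencies exceeds its mean by more than $\theta/4$ with probability at most $e^{-\theta^2N/8}\le e^{-2m}$. There are at most $2^m$ choices in each case, so (i) and (ii) hold with probability $1-o(1)$.

For (iii), use Theorem~\ref{thm:GS}, noting that $d+3k\le c_\beta m$ for large $m$. The function $\sat_j$ is a product of $k$ idempotents $\pi_e=(1+\sigma_e\chi_e)/2$, and $L_0(\pi_eh^2)=L_0(h^2)$ when $\deg h\le d+3k$. Absorbing the other idempotents into the square, we may remove these factors one at a time.
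\end{proof}

\begin{proposition}\label{prop:noise}
For the system in Lemma~\ref{lem:system}, the function $f=1-\theta-\val$ satisfies the hypotheses of Theorem~\ref{thm:lifting} with $\kappa=\frac\theta2\,26^{-m}$.
\end{proposition}

\begin{proof}
Clearly $|f|\le1$. Let $\Xi$ be the set of vectors in $\{\pm1\}^m$ with at most $d$ entries equal to $-1$. For $\xi\in\Xi$, let $L_\xi(h)$ be the value of $L_0$ on the function $z\mapsto h(\xi_1z_1,\dots,\xi_mz_m)$. Put $L_1=\E_{\xi\in\Xi}L_\xi$.

Let $\deg g\le d$. Then $L_\xi(g^2)\ge0$, and $L_\xi(\sat_j\,g^2)=L_\xi((\sat_j\,g)^2)\ge0$ for every $j$. If $\xi$ equals $1$ on $V_j$, then $L_\xi(\sat_j\,g^2)=L_\xi(g^2)$. By Lemma~\ref{lem:system}(ii), this is the case for at least $(1-\theta/2)N$ indices $j$. Hence $L_\xi(\val\cdot g^2)\ge(1-\theta/2)L_\xi(g^2)$, and so
\begin{equation}\label{eq:loc}
L_1(fg^2)\le-\tfrac\theta2L_1(g^2).
\end{equation}

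Next we bound $L_1(g^2)$ from below. Every $h$ of degree at most $d$ can be written as
\[
h(z)=\sum_{|R|\le d}a_R\prod_{i\in R}\frac{1-z_i}2 .
\]
By M\"obius inversion, $a_R$ is a signed sum of $2^{|R|}$ values of $h$ on $\Xi$. Thus $\|h\|_\infty\le3^m\max_\Xi|h|$, and therefore $\E h^2\le18^m\,\E_{\xi\in\Xi}h(\xi)^2$. In other words, the matrix
\[
\Lambda=\big(\E_{\xi\in\Xi}\,\chi_R(\xi)\chi_{R'}(\xi)\big)_{|R|,|R'|\le d}
\]
satisfies $\Lambda\succeq18^{-m}I$.

The matrix $\Lambda_0=(L_0(\chi_R\chi_{R'}))_{|R|,|R'|\le d}$ is psd with unit diagonal. The corresponding matrix of $L_1$ is the entrywise product $\Lambda_0\circ\Lambda$. By the Schur product theorem,
\[
\Lambda_0\circ\Lambda\succeq18^{-m}\,\Lambda_0\circ I=18^{-m}I .
\]
Hence $L_1(g^2)\ge18^{-m}\E g^2$. The functional $L=2^{-m/2}L_1$ has norm at most one by~\eqref{eq:normL}. It satisfies~\eqref{eq:strict} by~\eqref{eq:loc}, since $18\sqrt2<26$.
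\end{proof}

\begin{theorem}\label{thm:hard}
Fix $k$ and $\theta$, let $\delta$ be as in Lemma~\ref{lem:system}, and put $b=\lceil10^{12/\delta}\rceil$. For all large $m$, the function $f=1-\theta-\val$ satisfies
\[
\qrk\big(F_{f,b}[\CR]\big)\ge2^m\qquad\text{for every large }\CR\subseteq[b]^m .
\]
\end{theorem}

\begin{proof}
We have $b^{(d+1)/4}\ge1000^m$. By Theorem~\ref{thm:lifting} and Proposition~\ref{prop:noise}, the square of the quotient rank is at least $\frac\theta{10}(1000/208)^m$. This exceeds $4^m$ for large $m$.
\end{proof}

The case $k=1$ has a direct interpretation. Each row of $F_{f,b}$ is a system of parity equations on $bm$ variables in which no assignment satisfies more than a fraction $\frac12+\frac\theta4$ of the equations. Since $b$ is a constant, certifying the much weaker bound $1-\theta$ for all these systems requires size exponential in the number of variables, with or without denominators.

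\section{Graphs with high $\tilde\nu$-rank}

We now realize the pattern matrix of Theorem~\ref{thm:hard} through graph matrices. Given the integer $C$, put
\[
\Delta=6C,\qquad\theta=\frac1{\Delta-1},\qquad k=\lceil\log_2\Delta\rceil .
\]
Take the $k$-system of Lemma~\ref{lem:system} and the constant $b$ of Theorem~\ref{thm:hard}.

\begin{definition}
For $S\in[b]^m$, the graph $G_S$ has as vertices the triples $(j,a,\ell)$ with $j\in[N]$, $a\in\Omega^{V_j}$ and $\ell\in[\Delta]$. Two distinct vertices $(j,a,\ell)$ and $(j',a',\ell')$ are adjacent in either of the following cases:
\begin{enumerate}
\item[(a)] the assignments $a$ and $a'$ differ on some block in $V_j\cap V_{j'}$;
\item[(b)] $(j,a)=(j',a')$, and the selected bits $(a^i_{S_i})_{i\in V_j}$ violate constraint $j$.
\end{enumerate}
\end{definition}

The vertex set does not depend on $S$. It has at most $Km$ elements, where $K=\Delta\lceil16/\theta^2\rceil2^{3kb}$ depends only on $C$. For $w\in\Omega^m$, let
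\[
Y(w)=\{(j,w|_{V_j},\ell): j\in[N],\ \ell\in[\Delta]\},
\]
and let $y(w)$ be the indicator vector of $Y(w)$ divided by $\sqrt{\Delta N}$. This is a nonnegative unit vector.

\begin{lemma}\label{lem:graph}
For every $S$ we have $\alpha(G_S)\le3N$. Moreover, for all $w$ and $t$,
\begin{equation}\label{eq:form}
y(w)^T\big(t(A_{G_S}+I)-J\big)y(w)=t\big(1+(\Delta-1)(1-\val(w_S))\big)-\Delta N .
\end{equation}
\end{lemma}

\begin{proof}
The subgraph induced by $Y(w)$ has no edges of type (a). It consists of $\Delta$ isolated vertices for each constraint satisfied by $w_S$, and a clique on $\Delta$ vertices for each violated constraint. This gives~\eqref{eq:form}.

The partial assignments in a stable set are pairwise consistent, so the set lies in some $Y(w)$. By Lemma~\ref{lem:system}(i), its size is at most
\[
N\big(\Delta\val(w_S)+1\big)\le N\big(\Delta2^{-k}+\Delta\theta/4+1\big)\le3N. \qedhere
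\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c=1/(2K)$ and $m=\lfloor n/K\rfloor$, so that $2^{cn}<2^m$ for large $n$. Extend each $G_S$ to $n$ vertices by adding vertices adjacent to all others, and extend each $y(w)$ by zeros. Lemma~\ref{lem:graph} remains valid.

Suppose that for every $S$, one of the schemes accepts $M_S=t_S(A_{G_S}+I)-J$ for some $t_S\le C\alpha(G_S)$. There are fewer than $2^m$ schemes, so a single scheme accepts $M_S$ for all $S$ in a large set $\CR$. By Lemma~\ref{lem:eval}, the matrix with entries $y(w)^TM_S\,y(w)$, for $S\in\CR$ and $w\in\Omega^m$, has quotient rank at most $2^{cn}$.

Soundness gives $t_S\ge1$, and Lemma~\ref{lem:graph} gives $t_S\le3CN=\Delta N/2$. Hence
\[
\theta_S:=\frac{\Delta N/t_S-1}{\Delta-1}\ge\theta .
\]
By~\eqref{eq:form}, the function $f=1-\theta-\val$ satisfies
\[
f(w_S)=\frac{y(w)^TM_S\,y(w)}{t_S(\Delta-1)}+(\theta_S-\theta).
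\]
Thus $F_{f,b}[\CR]$ arises from the previous matrix by scaling rows by positive constants and adding nonnegative constants to rows. Its quotient rank is therefore at most $2^{cn}<2^m$. This contradicts Theorem~\ref{thm:hard}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $c$ be as in Theorem~\ref{thm:main}. If $c'>0$ is small enough and $r=\lfloor c'n\rfloor$, then $(n+1)\binom{n+r+2}{r+2}\le2^{cn}$ for large $n$. Applying the theorem to Example~\ref{ex:schemes}(a) gives a graph with $\tilde\nu^{(r)}(G)\ge C\alpha(G)$. The same inequality holds at all lower levels, because the cones increase with $r$. The upper bound on the $\tilde\nu$-rank is~\eqref{eq:BV}. This proves (i).

For (ii), we may assume that $\CU$ is finite-dimensional. Applying the theorem to Example~\ref{ex:schemes}(b) gives $(n+1)\dim\CU>2^{cn}$. This suffices once $c'<c$.
\end{proof}

\section{Example: separating quotient rank and psd rank}\label{sec:sep}

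Theorem~\ref{thm:hard} is not a formal consequence of the corresponding bound on psd rank. The same parity systems, with a smaller gap, show that denominators can save an exponential factor.

Take $k=1$ and $\theta=1/2$, with the system of Lemma~\ref{lem:system} and the constant $b$ of Theorem~\ref{thm:hard}. Let $u_j=1-\sat_j$, and let $u=\sum_ju_j$ be the number of violated equations. The system is unsatisfiable, so $u\ge1$ everywhere.

\begin{proposition}
Let $f=(u-1)/N$. For large $m$, the matrix $F_{f,b}$ has quotient rank $O(m^2)$ and psd rank at least $2^m$.
\end{proposition}

\begin{proof}
Since $u_j^2=u_j$, we have
\[
u-1=\frac{\sum_{j\ne j'}u_ju_{j'}}{\sum_ju_j}.
\]
Each $u_j(w_S)$ is a nonnegative combination, with coefficients depending on $S$, of the $2^{3b}$ indicator functions of the values of $w|_{V_j}$. Let $B(w)$ be the diagonal matrix that lists all these indicators and their pairwise products. It has size $O(m^2)$, and it represents both the numerator and the denominator with nonnegative diagonal matrices $P_S$ and $Q_S$.

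Now suppose that $f(w_S)=\ip{P_S}{B(w)}$ with psd matrices of the least possible size $s$. Then $\sum_wB(w)\succ0$. We rescale the factorization by a volume argument, as in~\cite{BDP}. Let $\bar B$ maximize the determinant over the convex hull of the matrices $B(w)$. After a congruence we may assume that $\bar B=I/s$. Optimality gives $\ip{\bar B^{-1}}{B(w)-\bar B}\le0$, that is, $\tr B(w)\le1$. Also $\tr P_S=s\ip{P_S}{\bar B}\le s$, because $f\le1$.

We have $\ip{P_S}{B_S(z)}=f(z)$ for every $S$. Corollary~\ref{cor:blocks} therefore gives $h\in\Sigma_d$ with $\|f-h\|_\infty\le s\,(8/1000)^m$. Since $L_0(f)=-1/N$ and $L_0(h)\ge0$, inequality~\eqref{eq:normL} yields
\[
1/N\le2^{m/2}\,s\,(8/1000)^m .
\]
Hence $s\ge2^m$ for large $m$.
\end{proof}

\section{Conclusion and Discussion}

Free multipliers can describe cones that have no semidefinite lift, and denominators can shrink a psd factorization exponentially. They do not change the worst-case cost of bounding the stability number. For every constant approximation factor this cost is $2^{\Theta(n)}$, and the fixed multiplier $(\sum_ix_i)^{n-1}$ already attains it.

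Theorem~\ref{thm:main} treats constant factors only. In our construction the block length $b$, and with it the number of vertices, grows quickly with $C$. We do not know whether schemes of size $2^{n^{o(1)}}$ can achieve a factor $n^{1-\epsilon}$ for some fixed $\epsilon>0$.

The proof also uses soundness on all real matrices, through the matrices $D_j$ in Lemma~\ref{lem:eval}. It does not cover tests that read the edge set as a Boolean input and need only be correct on graphs. Lower bounds for monotone tests of that kind would concern a semidefinite analogue of the monotone linear programming circuits of~\cite{OP}.

\end{document}
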